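\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The discontinuity set of bounded minimizers]{The optimal dimension of the approximate discontinuity set for bounded minimizers with nonstandard growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that bounded scalar minimizers of autonomous integrals with $(p,q)$-growth are approximately continuous outside a set of Hausdorff dimension at most $n-2p$, whatever the gap $q-p$. Smooth integrands with fractal singularities prove that this bound is optimal for $n\ge6$ and $\frac{n-1}{n-2}\le p<\frac{n-1}2$. We also construct bounded discontinuous minimizers in dimension five.
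\end{abstract}
\maketitle

\section{Introduction}

The regularity theory of integrals with $(p,q)$-growth goes back to Marcellini \cite{M89,M91}. His examples and that of Giaquinta \cite{Gia} show that scalar minimizers of autonomous integrals may be unbounded along a line when $q$ is large. Minimizers are locally bounded if $\frac1p-\frac1q\le\frac1{n-1}$ \cite{HS}, and locally Lipschitz continuous if $\frac qp<1+\frac2{n-1}$ \cite{BS}.

Minimizers which are known to be bounded behave better. In the autonomous case they are Lipschitz continuous for $q<p+2$ in every dimension (see \cite{AT,CKP,Choe,ELM}), and for orthotropic integrands no gap condition is needed \cite{BB}. For non autonomous integrands, the effect of boundedness on the gap was studied by Colombo and Mingione \cite{CM} in the double phase case, and by Eleuteri and Passarelli di Napoli \cite{EP} for radial integrands with Sobolev coefficients.

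This raises the question of how much regularity boundedness provides when the gap is left free. In the presence of coefficients it provides essentially none. By the examples of Fonseca, Mal\'y and Mingione \cite{FMM} and of Balci, Diening and Surnachev \cite{BDS}, double phase minimizers can be singular on sets of dimension up to $n-p$, as any function in $W^{1,p}$ can. Those sets are prescribed by the coefficient, a device which is not available for autonomous integrals. Bounded singular minimizers of autonomous integrals were recently found by De Filippis \cite{DF} and Gmeineder \cite{Gm}, for integrands of linear growth.

Here we consider the superlinear functional
\begin{equation}\label{fun}
\int_\Omega F(Du)\,dx,\qquad u:\Omega\subset\R^n\to\R,
\end{equation}
and we find that the critical dimension is $n-2p$. We write $\br\xi=(1+|\xi|^2)^{1/2}$ and assume that $F\in C^2(\R^n)$ satisfies
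\begin{gather}
\nu\br\xi^p\le F(\xi)\le L\br\xi^q,\tag{F1}\\
D^2F(\xi)\ge\nu\br\xi^{p-2}I,\tag{F2}\\
|D^2F(\xi)|\le L\br\xi^{q-2},\tag{F3}
\end{gather}
for all $\xi\in\R^n$, where $1<p\le q<\infty$ and $0<\nu\le L$.

\begin{definition}
A function $u\in W^{1,1}_\loc(\Omega)$ with $F(Du)\in L^1_\loc(\Omega)$ is a local minimizer of \eqref{fun} if $\int_BF(Du)\le\int_BF(Dv)$ for all balls $B\Subset\Omega$ and all $v\in u+W^{1,1}_0(B)$. Its approximate discontinuity set $S_u$ consists of the points $x\in\Omega$ for which no $c\in\R$ satisfies $r^{-n}\int_{B_r(x)}|u-c|\to0$ as $r\to0$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
{\rm(i)} Let $n\ge6$, $\frac{n-1}{n-2}\le p<\frac{n-1}2$ and $d<n-2p$. There exist $q>p$, an integrand $F\in C^\infty(\R^n)$ satisfying {\rm(F1)--(F3)}, a box $\Omega\subset\R^n$ and a bounded local minimizer $u$ of \eqref{fun} such that
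\[
\dim_{\mathcal H}S_u>d.
\]
{\rm(ii)} Let $n=5$ and $1<p<\frac43$. There exist $q$, $F$, $\Omega$ as above and a bounded local minimizer which is essentially discontinuous at every point of a segment in $\Omega$.
\end{theorem}

For $p=2$ we obtain smooth uniformly convex integrands of polynomial growth with bounded minimizers whose discontinuity sets have dimension larger than any given number below $n-4$. The exponent $q$ is large, and we make no attempt to optimize it.

The proof has several steps. In Section \ref{s31} we show that a function $U$ of $n-1$ variables is uniformly close to a minimizer as soon as it admits an approximate stress field whose divergence is not too large. The last variable acts as a stiff direction, as in \cite{Gia,M91}, and the integrand is built from prescribed supporting planes, in the spirit of \cite{Mo,SY}. Since only a uniform estimate is required, $U$ can be assembled from Lipschitz pieces. The basic piece, described in Section \ref{s32}, is a calibrated polyhedral saddle which concentrates the stress in a thin tube. In Sections \ref{s33} and \ref{s34} we nest copies of it, turning and multiplying the tubes at each step. Section \ref{s4} contains an a priori estimate, and the proofs are completed in Section \ref{s5}.

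That estimate gives our second result, which shows that the dimension in Theorem \ref{main}(i) cannot be exceeded.

\begin{theorem}\label{upper}
Let $n\ge2$, and let $u\in L^\infty_\loc(\Omega)$ be a local minimizer of \eqref{fun} under {\rm(F1)--(F3)}, with arbitrary $1<p\le q<\infty$. Then $u\in W^{1,2p}_\loc(\Omega)$. In particular $\dim_{\mathcal H}S_u\le n-2p$ if $2p\le n$.
\end{theorem}

Thus, for $n$ and $p$ as in Theorem \ref{main}(i), the supremum of $\dim_{\mathcal H}S_u$ over all $q$, $F$ and bounded $u$ equals $n-2p$. By Lemma \ref{FZ} below, the exponent $2p$ is then optimal too. We do not determine the optimal dimension for the other values of $n$ and $p$, and our construction does not reach $n\le4$.

\section{Preliminary}

The letter $C$ stands for positive constants which may change from line to line, and $\e_i$ for the coordinate vectors. In any number of variables we use the Lipschitz cut off function
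\[
\chi(Z)=\min\{1,(2-2|Z|_\infty)_+\},
\]
which equals $1$ for $|Z|_\infty\le\frac12$ and $0$ for $|Z|_\infty\ge1$.

Boxes are open and have sides parallel to the axes. A box with center $c$ and half sides $\rho_i$ has \emph{normalized coordinates} $X_i=(x_i-c_i)/\rho_i$. In these coordinates a gradient $\xi$ has components $\rho_i\xi_i$ and a vector field $\sigma$ has components $\sigma_i/\rho_i$. With this convention $\sigma\cdot\xi$ and $\dv\sigma$ do not depend on the box.

We need two classical facts, for which we refer to \cite[Lemma 7.1]{Giusti} and \cite[Sections 2.6 and 3.3]{Z} respectively.

\begin{lemma}\label{iter}
Given $C,\kappa>0$ there is $y_0>0$ with the following property. If $y:[0,1]\to[0,y_0]$ is nonincreasing and $y(l)\le\big(Cy(k)/(l-k)\big)^{1+\kappa}$ for $0\le k<l\le1$, then $y(\frac1{10})=0$.
\end{lemma}

\begin{lemma}\label{FZ}
If $u\in W^{1,r}_\loc(\Omega)$ with $1<r\le n$, then $\dim_{\mathcal H}S_u\le n-r$.
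\end{lemma}

\section{The approximation}

In this section $m=n-1$, and points of $\R^n$ are written $(x,t)\in\R^m\times\R$.

\subsection{An approximation lemma}\label{s31}

Let $Q_0\subset\R^m$ be a box and $0<\theta<\frac12$. We consider triples $(U,\sigma,g)$, where $U:Q_0\to\R$, $\sigma:Q_0\to\R^m$ and $g:Q_0\to[1,\infty)$. To each point we attach the affine function
\[
\cL_x(\xi)=\sigma(x)\cdot\xi-g(x).
\]
One should think of $\sigma$ as the stress and of $g$ as the conjugate integrand evaluated at $\sigma$. Convexity is expressed by the condition
\begin{equation}\label{M}
\cL_{x'}(DU(x))\le\cL_x(DU(x))+g(x)^{1-2\theta}
\end{equation}
for all $x,x'$ outside a null subset of $Q_0$. We discard such null sets without further notice.

\begin{lemma}\label{lift}
There is $\varepsilon_0=\varepsilon_0(n,\theta)>0$ with the following property. Let $p>1$, $U\in W^{1,p}(Q_0)\cap L^\infty(Q_0)$ and $\sigma\in L^{p'}(Q_0;\R^m)$ with $\dv\sigma\in L^1(Q_0)$. Assume \eqref{M} and
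\begin{equation}\label{H}
|\sigma|+|\dv\sigma|\le g^{1-\theta},\qquad \br{DU}^p\le g^{1-2\theta},\qquad\int_{Q_0}g\,dx\le\varepsilon_0.
\end{equation}
Then there exist $q>p$, $F\in C^\infty(\R^n)$ satisfying {\rm(F1)--(F3)}, and a minimizer $u$ of \eqref{fun} in $\Omega=Q_0\times(-1,1)$ such that
\[
|u(x,t)-U(x)|\le\tfrac1{10}\qquad\text{a.e. in }\Omega.
\]
\end{lemma}

\begin{proof}
For $\zeta=(\xi,\xi_n)\in\R^m\times\R$ define the convex function
\[
F_0(\zeta)=\sup_x\big\{\cL_x(\xi)+2g(x)^{1-\theta}|\xi_n|\big\}.
\]
By \eqref{H}, $F_0(\zeta)\le\sup_{g>0}(3g^{1-\theta}|\zeta|-g)\le C|\zeta|^{1/\theta}$. Convexity then gives $F_0\ge-C\br\zeta$ and $|DF_0|\le C\br\zeta^{1/\theta-1}$. With a standard even mollifier $\varphi$ and a small $c>0$, set
\[
\delta(\zeta)=c\br\zeta^{-1/\theta},\qquad F_1(\zeta)=\int F_0(\zeta+\delta(\zeta)z)\varphi(z)\,dz.
\]
Then $F_0\le F_1\le F_0+1$. Moving the derivatives to the kernel shows that $F_1$ is smooth and that $|D^2F_1|\le Cc^{-2}\br\zeta^{3/\theta}$. The chain rule, applied first to smooth convex approximations of $F_0$, gives
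\[
D^2F_1\ge-C\br\zeta^{1/\theta-1}|D^2\delta|\,I\ge-Cc\br\zeta^{-3}I.
\]
Hence, for $c$ small, $F=F_1+\br\zeta^p$ satisfies (F2) and (F3) with $q=p+2+3/\theta$. It satisfies (F1) after the addition of a constant, which we omit.

Regard $U$ as a function on $\Omega$. By \eqref{M} and \eqref{H},
\begin{equation}\label{up}
F(DU,0)\le\cL_x(DU)+3g^{1-2\theta}\in L^1(\Omega).
\end{equation}
Let $u$ minimize \eqref{fun} in $U+W^{1,p}_0(\Omega)$. It is bounded by the maximum principle, and
\begin{equation}\label{low}
F(Du)\ge\cL_x(D_xu)+2g^{1-\theta}|u_t|+\br{Du}^p.
\end{equation}
For $k\ge0$ put
\[
v=(u-U-k)_+,\qquad A_k=\{v>0\},\qquad y(k)=\int_{A_k}g^{1-2\theta}.
\]
Comparing $u$ with $u-v$ and using \eqref{up} and \eqref{low}, we get
\[
\int_\Omega\big(\sigma\cdot D_xv+2g^{1-\theta}|v_t|\big)+\int_{A_k}\br{Du}^p\le3y(k).
\]
Since $v\in W^{1,p}_0\cap L^\infty$, we have $\int\sigma\cdot D_xv=-\int v\dv\sigma\ge-\int g^{1-\theta}v$. Moreover $\int_{-1}^1v\,dt\le\int_{-1}^1|v_t|\,dt$ for a.e.\ $x$. It follows that
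\[
\int_\Omega g^{1-\theta}v\le3y(k),\qquad\int_\Omega|Dv|\le\int_{A_k}\big(\br{Du}^p+\br{DU}^p\big)\le4y(k).
\]
For $l>k$, Chebyshev's and Sobolev's inequalities now yield
\[
\int_{A_l}g^{1-\theta}\le\frac{3y(k)}{l-k},\qquad|A_l|\le\Big(\frac{C(n)y(k)}{l-k}\Big)^{\frac n{n-1}}.
\]
By H\"older's inequality,
\[
y(l)\le\Big(\int_{A_l}g^{1-\theta}\Big)^{\frac{1-2\theta}{1-\theta}}|A_l|^{\frac\theta{1-\theta}}\le\Big(\frac{C(n)y(k)}{l-k}\Big)^{1+\kappa},\qquad\kappa=\frac\theta{(1-\theta)(n-1)}.
\]
As $y(0)\le2\varepsilon_0$, Lemma \ref{iter} gives $u\le U+\frac1{10}$. The same argument with $v=(U-u-k)_+$ and the competitor $u+v$ gives the lower bound.
\end{proof}

\subsection{A calibrated saddle}\label{s32}

In this subsection only, $(x,y,z)$ denotes a point of $\R^3$, and $\Pi=[-1,1]^2$.

\begin{lemma}\label{saddle}
There exist a Lipschitz function $P(y,z)$ on $\R^2$ and a divergence free field $T=(T_1,T_2,T_3)$ on $\R^3$ with the following properties.
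\begin{itemize}
\item[(i)] $P=0$ on $\Pi$, and $|P_y|+|P_z|=1$ a.e.\ outside $\Pi$. If one of $y,z$ is at least $4$ and the other lies in $[-\frac12,\frac12]$, then $|P|\ge\frac12$.
\item[(ii)] At a.e.\ point either $T=\e_1$, or $T_1=0$ and $|T_2|,|T_3|\le1$. The first alternative holds on $[-1,1]^3$, and it does not occur outside $[-7,7]\times[-3,3]^2$.
\item[(iii)] $T\cdot(1,P_y,P_z)=1$ a.e.\ on $\{|x+P(y,z)|<1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let
\[
\Sigma=\{y>1,\ z>y-2\}\cup\{y\le1,\ z>2-y\}.
\]
Its boundary consists of the right side of $\Pi$ and of the rays $(1+r,-1+r)$ and $(1-r,1+r)$, $r\ge0$. The rotation $\varrho(y,z)=(-z,y)$ maps the first ray onto the second, and the sets $\varrho^j\Sigma$, $0\le j\le3$, tile the complement of $\Pi$. Put $P=0$ on $\Pi$ and $P=y-1$ on $\Sigma$, and extend by $P\circ\varrho=-P$. The values on the two rays are $r$ and $-r$, so $P$ is continuous. Property (i) follows, since $P=z+1$ for $y\ge4$, $|z|\le\frac12$, and $P=y-1$ for $z\ge4$, $|y|\le\frac12$.

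Consider the triangle and the half strip
\[
\Delta=\{1<y<3,\ y-2<z<1\},\qquad\Gamma=\{1<y<3,\ z>1\},
\]
both contained in $\Sigma$, and write $\epsilon=\operatorname{sign}x$. We define three fields, each equal to zero outside the sets listed:
\begin{align*}
T^0&=\begin{cases}
\e_2-\e_3&(y,z)\in\Sigma,\ y<1,\\
\e_2&(y,z)\in\Gamma,\\
\e_2+\e_3&(y,z)\in\Sigma,\ y>3,
\end{cases}\\
T^1&=\begin{cases}
\e_1&(y,z)\in\Delta,\ |x|+z<4,\\
\epsilon\,\e_3&(y,4-|x|)\in\Delta,\ |x|+z>4,
\end{cases}\\
T^2&=\begin{cases}
\e_1&(y,z)\in\Pi,\ |x|+y<6,\\
\epsilon\,\e_2&(y,z)\in\Pi,\ |x|+y>6,\ |x|<7,\\
\epsilon\,(\e_2+\e_3)&(y,z)\in\Delta,\ 5<|x|<7,\\
\epsilon\,\e_3&(y,z)\in\Gamma,\ 5<|x|<7.
\end{cases}
\end{align*}
Each is piecewise constant with continuous normal component across every interface, and is therefore divergence free.

Let $O(x,y,z)=(-x,\varrho(y,z))$. The operation $V\mapsto-O\,V\circ O^{-1}$ preserves divergence free fields and both alternatives in (ii). It also preserves the scalar product with $D(x+P)$, because $x+P$ changes sign under $O$. Let $T$ be the sum of $T^2$ and of the four images of $T^0+T^1$ under the powers of this operation.

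Over $\Sigma$, the field $T^1$ vanishes for $|x|>5$ and $T^2$ vanishes for $|x|<5$. They overlap with $T^0$ only over $\Gamma$, where the sum is $\e_2\pm\e_3$. This gives (ii). Property (iii) is clear over $\Pi$, so it remains to check it over $\Sigma$, where it reads $T_1+T_2=1$. Over $\Sigma\setminus\Delta$ we have $T_1=0$ and $T_2=1$. Over $\Delta$ the condition $|x+P|<1$ forces $|x|<3$, and so $T=\e_1$.
\end{proof}

Let $\lambda\ge2$ and $\Theta(r)=\max\{-1,\min\{1,r\}\}$. For $K\ge2$ let $\Theta_K$ be the odd continuous function which is affine on $[0,\frac1K]$ and on $[\frac1K,1]$, with $\Theta_K(\frac1K)=1-\frac1\lambda$ and $\Theta_K=1$ on $[1,\infty)$. Then $\frac1\lambda\le\Theta_K'\le K$ on $(-1,1)$. For $\Lambda\ge2$ we set
\begin{equation}\label{w}
w=\Theta\big(\lambda^2(x+P)\big)+\chi(y,z)\big[\Theta_\Lambda(\lambda^2x)-\Theta(\lambda^2x)\big].
\end{equation}
This function satisfies $|w|\le1$, $0\le w_x\le\lambda^2\Lambda$, $|w_y|+|w_z|\le\lambda^2$ and
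\begin{equation}\label{cal}
T\cdot Dw=\max\{w_x,\ |w_y|+|w_z|\}\qquad\text{a.e. in }\R^3.
\end{equation}
Outside $\R\times\Pi$, identity \eqref{cal} follows from (i) and (iii). In $\R\times\Pi$ the gradient vanishes for $|x|>\lambda^{-2}$, while for $|x|<\lambda^{-2}$ we have $T=\e_1$ and $w_x\ge\lambda\ge2\ge|w_y|+|w_z|$.

\subsection{The inductive step}\label{s33}

Let $m\ge4$. Fix $s\in(0,1)$ if $m\ge5$, and put $s=0$ if $m=4$. Let $\eta\in(0,\frac12)$ be small and $\theta=\eta^8$. With a large number $G$ we associate
\[
\lambda=G^{3\theta},\qquad h=G^{\eta^4},\qquad R=G^\eta,\qquad J=\lfloor R^s\rfloor .
\]
The same quantities for $G^+=RG=G^{1+\eta}$ carry the superscript $+$. We take $\eta$ so small that
\begin{equation}\label{par}
\lambda^{30}\le h^\eta,\qquad h^5\le R^{1-s(1+\eta)}.
\end{equation}

A \emph{configuration of level $G$} consists of a triple $(U,\sigma,g)$ on $Q_0$, a finite family of disjoint translates of one box in $Q_0$, called the \emph{active boxes}, and a labelling of the coordinate directions by $1,\dots,m$. We require that $U$ is Lipschitz, that $g\le G$, that \eqref{M} holds, and that the following conditions are satisfied in the normalized coordinates of each active box.
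\begin{itemize}
\item[(a)] In the box, $g=G$, $\sigma=\bar\sigma$ and $U=AX_1+BX_m$. The constants $\bar\sigma$, $A\in[\frac12,1]$ and $B\in[0,\lambda^{-2}]$ are the same for all active boxes. We write $\bar\cL(\xi)=\bar\sigma\cdot\xi-G$.
\item[(b)] In all of $Q_0$ we have $|\partial_iU|\le\lambda^3$ and $|\sigma_i|\le hG$ for every $i$. If $m\ge5$, we also have $|\sigma_i|\le G/(hR^s)$ for $i\ge4$.
\item[(c)] $\cL_x(\xi)\le\bar\cL(\xi)$ for all $x\in Q_0$, whenever
\begin{equation}\label{cone}
\xi_1\ge\lambda^{-2}\big(1+\max_{i\ge2}|\xi_i|\big).
\end{equation}
\end{itemize}

Let $\pi$ be the cyclic permutation
\[
2\mapsto1\mapsto m\mapsto3\mapsto4\mapsto\dots\mapsto m-1\mapsto2,
\]
which for $m=4$ means $2\mapsto1\mapsto4\mapsto3\mapsto2$. Let $\alpha=(1,0,1,1)$ if $m=4$. If $m\ge5$, let
\[
\alpha_1=\alpha_2=\alpha_3=0,\qquad\alpha_i=s\quad(4\le i\le m-2),\qquad\alpha_{m-1}=\alpha_m=1+s.
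\]

\begin{lemma}\label{step}
Let $G$ be large in terms of $m,s,\eta$. Every configuration of level $G$ with $A(1-\frac5\lambda)\ge\frac12$ can be changed, inside its active boxes, into a configuration $(U^+,\sigma^+,g^+)$ of level $G^+$ with the following properties.
\begin{itemize}
\item[(i)] $A^+\ge A(1-\frac5\lambda)$. In the old active boxes $|U^+|\le2$ and $g^+\ge G$. The distribution $\dv(\sigma^+-\sigma)$ is a function bounded by $G/\lambda$.
\item[(ii)] Each old active box contains $J^{m-3}$ new ones, all lying in $\{|X_1|\le\frac1\lambda,\ |X|_\infty\le\frac12\}$. The direction with label $i$ receives the label $\pi(i)$, and its side is divided by a factor between $R^{\alpha_i}$ and $h^2R^{\alpha_i}$.
\end{itemize}
\end{lemma}

\begin{proof}
Here $C$ depends only on $m$. We make the same changes in all active boxes. Set
\[
b=\frac G{\lambda^5},\qquad\frac1a=\lambda^7\Big(R-1-\frac1\lambda\Big),\qquad\Lambda=\lambda^{12}h,\qquad
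K=\begin{cases}\lambda^{20}h&\text{if }m\ge5,\\ \lambda^9R&\text{if }m=4.\end{cases}
\]
By \eqref{par}, $K\ge\lambda^8\Lambda$ in both cases.

\medskip\noindent{\bf Step 1. Steepening and subdivision.}
With $X'=(X_2,\dots,X_m)$, replace $U$ in an active box by
\[
\tilde U=U+\chi(X')\big[A(\Theta_K(X_1)-X_1)-B\chi(X_1)X_m\big].
\]
The boundary values are unchanged. We have $\frac1{4\lambda}\le\partial_1\tilde U\le2K$ and $|\partial_i\tilde U|\le C$ for $i\ge2$, so $D\tilde U$ satisfies \eqref{cone}. By (c), condition \eqref{M} still holds.

Cut the box $\{|X_1|<\frac1K,\ |X'|_\infty<\frac12\}$ into $J$ equal parts in each direction $i\ge4$. We call the resulting $J^{m-3}$ boxes \emph{cells}. In the normalized coordinates $Y=(Y_1,Y')$ of a cell we have $\tilde U=\tilde AY_1$, where $\tilde A=A(1-\frac1\lambda)$. In Steps 2 and 3 we use these coordinates unless stated otherwise.

\medskip\noindent{\bf Step 2. Insertion of the saddle.}
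Let $\Psi(Y)=(\lambda^6Y_2,Y_{m-1}/a,Y_m/a)$ and $W=w\circ\Psi$, with $w$ as in \eqref{w}. Let
\begin{gather*}
\beta(r)=\big(1-\tfrac1\lambda\big)\min\big\{1-\tfrac2\lambda,\ (1-\tfrac1\lambda-|r|)_+\big\},\qquad\beta_0(r)=\min\{1,\lambda(1-|r|)\},\\
\phi(Y)=\tilde A\,\beta(Y_1)\chi(2Y'),\qquad\kappa=\frac b{\lambda^6a},\\
D=\big\{|Y_1|<1-\tfrac1\lambda,\ |Y_i|<\tfrac12\text{ for }2\le i\le m-2\big\}.
\end{gather*}
In each cell we define
\begin{align*}
U^+&=\tilde AY_1+\phi W+\lambda^4Y_2\,\chi(\lambda^6Y_2/14)\,\beta_0(Y_1)\chi(Y'),\\
\tau&=\mathbf 1_D\,\chi(Y_{m-1},Y_m)\,\big(\kappa T_1\e_2+bT_2\e_{m-1}+bT_3\e_m\big)\circ\Psi,\\
\sigma^+&=\bar\sigma+\tau,\qquad g^+=G+G/\lambda+\lambda^4\tau_2 .
\end{align*}
Outside the cells we keep the triple of Step 1 and put $\tau=0$. The function $U^+$ is Lipschitz, since it equals $\tilde U$ on the boundary of each cell.

We call $\{\tau_2\ne0\}$ the \emph{core}. By Lemma \ref{saddle}(ii), it lies in $D\cap\{|Y_2|\le7\lambda^{-6},\ |Y_{m-1}|,|Y_m|\le3a\}$. In the core $\tau=\kappa\e_2$ and, by the choice of $a$, $g^+=G^+$. The field $\tau$ is tangent to $\partial D$ and $T$ is divergence free. Hence $\dv\tau$ comes only from the factor $\chi(Y_{m-1},Y_m)$, and $|\dv\tau|\le Cb\le G/\lambda$.

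Write $DU^+=\phi\,DW+\omega$ in a cell. Then
\begin{equation}\label{om}
\frac1{3\lambda}\le\omega_1\le C,\qquad-2\lambda^4\le\omega_2\le\lambda^4,\qquad|\omega_i|\le C\quad(i\ge3),
\end{equation}
and $\omega_2=\lambda^4$ in the core. For $\omega_1$ we use $|\beta'|\le1-\frac1\lambda$ where $|Y_1|<1-\frac1\lambda$, and $\omega_1\ge\tilde A-14/\lambda$ elsewhere. For $\omega_2$ we use that $\phi$ depends on $Y_2$ only where $|Y_2|\ge\frac14$, and there the last term of $U^+$ vanishes.

\medskip\noindent{\bf Step 3. Verification of \eqref{M}.}
Consider the sublinear function
\[
H(\xi)=\max\{\kappa\xi_2,\ b|\xi_{m-1}|+b|\xi_m|\}.
\]
Outside the cells the affine functions $\cL_{x'}$ are unchanged. For $x'$ in a cell,
\begin{equation}\label{new}
\cL^+_{x'}(\xi)=\bar\cL(\xi)-\frac G\lambda+\tau(x')\cdot(\xi-\lambda^4\e_2)\le\bar\cL(\xi)-\frac G\lambda+H(\xi-\lambda^4\e_2).
\end{equation}

Let $\xi=DU^+(x)$. If $x$ lies outside the cells, then $|\xi_i|\le\lambda^3$ for $i\ge2$, and so $H(\xi-\lambda^4\e_2)\le2b\lambda^3\le G/\lambda$. The functions \eqref{new} are therefore at most $\bar\cL$ at $\xi$. Since $\bar\cL$ is one of the old functions, \eqref{M} holds at $x$.

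Now let $x$ lie in a cell. Where $\phi>0$, both cut off factors in $\tau$ equal $1$, so \eqref{cal} gives $H(DW)=\tau\cdot DW$. Using \eqref{om} and $\tau_2(\omega_2-\lambda^4)=0$, we obtain
\begin{equation}\label{own}
H(\xi-\lambda^4\e_2)\le\phi H(DW)+Cb\le\tau(x)\cdot(\xi-\lambda^4\e_2)+Cb.
\end{equation}
We claim that every old function satisfies
\begin{equation}\label{old}
\cL_{x'}(\xi)\le\bar\cL(\xi)+H(\xi-\lambda^4\e_2)+Cb.
\end{equation}
In the coordinates $X$, the first component of $\xi$ is at least $K/(3\lambda)$, and the second is bounded by $C\lambda^8\Lambda\le CK$.

If $m=4$, the other two components are bounded by $C\lambda^2/a\le CK$. Thus $\xi$ satisfies \eqref{cone}, and \eqref{old} follows from (c).

If $m\ge5$, the third component is bounded by $C$, so $(\xi_1,\xi_2,\xi_3,0,\dots,0)$ satisfies \eqref{cone}. In the coordinates $Y$, (b) gives $|\sigma_i(x')-\bar\sigma_i|\le4G/h\le b$ for $i\ge4$. Therefore $\cL_{x'}(\xi)\le\bar\cL(\xi)+b\sum_{i\ge4}|\xi_i|$, which together with \eqref{om} gives \eqref{old}.

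By \eqref{new}--\eqref{old}, for every $x'\in Q_0$,
\[
\cL^+_{x'}(\xi)\le\cL^+_x(\xi)+G/\lambda+Cb\le\cL^+_x(\xi)+G^{1-2\theta}.
\]
Since $g^+(x)\ge G$, this proves \eqref{M}.

\medskip\noindent{\bf Step 4. The new active boxes.}
In each cell we select the box
\[
|Y_1|<\lambda^{-3},\quad|Y_2|<\frac1{\lambda^8\Lambda},\quad|Y_i|<\frac14\ \ (3\le i\le m-2),\quad|Y_{m-1}|,|Y_m|<\frac a2 .
\]
It lies in the core, and (ii) follows from \eqref{par}. Let $Z$ be its normalized coordinates, for the moment with the old labels. In this box $U^+=A^+Z_2+B^+Z_1$, where
\[
A^+=A\big(1-\tfrac1\lambda\big)^3\big(1-\tfrac2\lambda\big)+\frac1{\lambda^4\Lambda},\qquad B^+=\tilde A\lambda^{-3}\le(\lambda^+)^{-2}.
\]
As $\pi(2)=1$ and $\pi(1)=m$, this gives (a), and (i) is now clear.

In the coordinates $Z$, the components of $DU^+$ are bounded by $\lambda^3$ outside the cells and by $C\lambda^2$ inside them. The components of $\bar\sigma$, and those of $\sigma^+$ outside the core, are bounded as follows:
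\[
\begin{array}{c|c|c|c}
i=1&i=2&3\le i\le m-2&i=m-1,\,m\\ \hline
\lambda^3KhG&2\lambda^8\Lambda hG&8hG&6\lambda^7hG^+
\end{array}
\]
All these numbers are at most $\lambda^{12}hG^+$. In the core $\sigma^+=\bar\sigma+S\e_2$, where
\[
S=\kappa\lambda^8\Lambda\in\big[\tfrac12\lambda^{16}hG^+,\ \lambda^{16}hG^+\big].
\]
By \eqref{par}, it follows that $|\sigma_i^+|\le h^+G^+$ everywhere. If $m\ge5$, the labels with $\pi(i)\ge4$ are $1$ and $3,\dots,m-2$. For these, \eqref{par} gives
\[
|\sigma_i^+|\le h^3G\le\frac{G^+}{h^+(R^+)^s}.
\]
This proves (b).

Finally, $\cL_x^+=\bar\cL^+$ in the core. Outside the core,
\[
\cL_x^+(\xi)-\bar\cL^+(\xi)\le G^++2\lambda^{12}hG^+\sum_i|\xi_i|-S\xi_2 .
\]
The right hand side is negative if $\xi_2\ge\lambda^{-3}(1+\max_{i\ne2}|\xi_i|)$. Since $(\lambda^+)^{-2}\ge\lambda^{-3}$, this proves (c).
\end{proof}

\subsection{The size of the active boxes}\label{s34}

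Define
\begin{equation}\label{pstar}
p_*=\frac m{\alpha_1+\dots+\alpha_m}=\begin{cases}\dfrac m{2+s(m-3)}&\text{if }m\ge5,\\[2mm] 4/3&\text{if }m=4.\end{cases}
\end{equation}
Since $\pi$ is a cycle, there is a unique vector $\gamma\in\R^m$ with zero mean such that
\[
\gamma_{\pi(i)}=\gamma_i+\alpha_i-1/p_*.
\]
Let $G_k=G_0^{(1+\eta)^k}$, with associated parameters $\lambda_k$, $R_k$, $J_k$. From now on the constants multiplying $\eta$ depend only on $m$ and $s$.

\begin{lemma}\label{size}
If $\eta$ is small and $G_0$ is large, there exist a box $Q_0$ and configurations $(U_k,\sigma^k,g_k)$ of level $G_k$, $k\ge0$, each obtained from the previous one by Lemma \ref{step}. The half sides of the active boxes of level $G_k$ are
\begin{equation}\label{sides}
\rho_i^k=G_k^{-1/p_*}R_k^{-\gamma_i+O(\eta)}=G_k^{-1/p_*+O(\eta)},
\end{equation}
and the union $E_k$ of these boxes satisfies $|E_k|\le G_k^{-2+C\eta}$. If $m\ge5$, then
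\begin{equation}\label{thin}
\min\{\rho_2^k,\rho_3^k\}/\rho_i^k\to0\quad\text{as }k\to\infty,\qquad\text{for }i\ne2,3.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma^0$ solve $(1+\eta)\gamma^0_{\pi(i)}=\gamma_i^0+\alpha_i-1/p_*$. Summing over $i$ shows that $\gamma^0$ has zero mean. On vectors with zero mean the system is invertible also for $\eta=0$, and so $\gamma^0=\gamma+O(\eta)$.

Let $Q_0$ have half sides $G_0^{-1/p_*}R_0^{-\gamma_i^0}$. Take $U_0=X_1$, $\sigma^0=0$ and $g_0=G_0$, with $Q_0$ as the only active box. This is a configuration. For $G_0$ large we have $\prod_k(1-5/\lambda_k)\ge\frac12$, so Lemma \ref{step} can be applied indefinitely.

Write $\rho_i^k=G_k^{-1/p_*}R_k^{-\gamma_i^k}$. Lemma \ref{step}(ii) gives
\[
\big|(1+\eta)\gamma^{k+1}_{\pi(i)}-\gamma_i^k-\alpha_i+1/p_*\big|\le2\eta^3.
\]
By induction $|\gamma^k-\gamma^0|_\infty\le2\eta^2$, which proves \eqref{sides}. The number $N_k=\prod_{j<k}J_j^{m-3}$ of active boxes satisfies
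\begin{equation}\label{count}
2^{-mk}(G_k/G_0)^{s(m-3)}\le N_k\le G_k^{s(m-3)}.
\end{equation}
The bound on $|E_k|$ follows, because $m/p_*\ge2+s(m-3)$.

If $m\ge5$, the equations for $\gamma$ give $\gamma_m<\gamma_1<\gamma_2$, $\gamma_4<\gamma_3$ and $\gamma_{m-1}<\gamma_2$. They also show that $\gamma_4,\dots,\gamma_{m-1}$ is an arithmetic progression. Hence $\gamma_i<\max\{\gamma_2,\gamma_3\}$ for $i\ne2,3$, and \eqref{thin} follows from \eqref{sides} when $\eta$ is small.
\end{proof}

\section{The higher integrability}\label{s4}

For $m\ge5$, the construction above keeps $G_k^2|E_k|$ constant up to small powers of $G_k$. The next estimate shows that the exponent $2$ here is forced. It rests on the inequality $\operatorname{tr}\big((D\sigma)^2\big)\ge0$ for the stress, whose quantitative form was used for uniformly elliptic equations by Guarnotta and Mosconi \cite{GM}. We test it with a concave function of the solution.

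\begin{lemma}\label{apriori}
Let $F\in C^2(\R^n)$ satisfy {\rm(F2)} and {\rm(F3)}, with $F(0)=0$ and $DF(0)=0$. Let $v\in C^1(B_r)\cap W^{2,2}_\loc(B_r)$ solve $\dv DF(Dv)=0$, with $|v|\le M$. Then
\[
\int_{B_{r/2}}|Dv|^{2p}\,dx\le C(n,p,q,\nu,L,M,r).
\]
\end{lemma}

\begin{proof}
Put $\sigma=DF(Dv)$, $e=\sigma\cdot Dv$ and $g=e-F(Dv)$. Then
\[
g=\int_0^1t\,D^2F(tDv)Dv\cdot Dv\,dt,
\]
so that $0\le g\le e$ and $|Dv|^p\le C(1+g)$. Also $Dg=\sum_i\partial_iv\,D\sigma_i$.

Let $\zeta\in C_c^\infty(B_r)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{r/2}$. By convexity $\sigma\cdot\xi\le g+F(\xi)$ for all $\xi$. Taking $\xi$ parallel to $\sigma$ with $|\xi|=1/(\varepsilon\zeta)$, we find that, where $\zeta>0$,
\begin{equation}\label{young}
|\sigma|\le\varepsilon\zeta g+C_\varepsilon\zeta^{1-q}\qquad(0<\varepsilon<1).
\end{equation}
Testing the equation with $\zeta^qv$ gives $\int\zeta^qe\le C\int\zeta^{q-1}|\sigma|$. By \eqref{young}, it follows that $\int\zeta^qe\le C$.

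The matrix $D\sigma=D^2F(Dv)D^2v$ is similar to a symmetric matrix, and so $\sum_{i,j}\partial_i\sigma_j\,\partial_j\sigma_i\ge0$. Let $\psi=\zeta^{2q}$. We multiply this inequality by $(M^2-v^2)\psi$ and integrate by parts twice, using $\dv\sigma=0$:
\begin{align*}
0&\le-\sum_i\int(M^2-v^2)\,\partial_i\psi\,\sigma\cdot D\sigma_i+2\int v\psi\,\sigma\cdot Dg\\
&=\int(M^2-v^2)D^2\psi\,\sigma\cdot\sigma-2\int v(e+g)\,\sigma\cdot D\psi-2\int\psi\,eg .
\end{align*}
Together with \eqref{young} and $g\le e$, this yields
\[
\int\zeta^{2q}eg\le C\int\big(\zeta^{2q-2}|\sigma|^2+\zeta^{2q-1}e|\sigma|\big)\le C\varepsilon\int\zeta^{2q}eg+C_\varepsilon\Big(1+\int\zeta^qe\Big).
\]
For $\varepsilon$ small we get $\int_{B_{r/2}}g^2\le C$, and the claim follows.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{upper}}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m=n-1$. If $m\ge5$, the number $p_*$ in \eqref{pstar} takes every value in $(\frac m{m-1},\frac m2)$ as $s$ varies in $(0,1)$. We choose $s$ so that $p<p_*$ and $d<n-2p_*$. If $m=4$, then $p<p_*$ by assumption. Conditions (F1)--(F3) are preserved when $p$ decreases. We may therefore suppose that $p$ is so close to $p_*$ that
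\begin{equation}\label{close}
p'(1-1/p_*)<2.
\end{equation}
We take first $\eta$ small and then $G_0$ large.

\medskip\noindent{\bf Step 1. The passage to the limit.}
Consider the configurations of Lemma \ref{size}. Since $\overline{E_{k+1}}\subset E_k$, the set $E=\bigcap_kE_k$ is compact, nonempty and of measure zero. By (b) and \eqref{sides},
\[
|DU_{k+1}|\le G_k^{1/p_*+C\eta},\qquad|\sigma^{k+1}|\le G_k^{1-1/p_*+C\eta}.
\]
The differences $U_{k+1}-U_k$ and $\sigma^{k+1}-\sigma^k$ vanish outside $E_k$, and $|E_k|\le G_k^{-2+C\eta}$. Hence $U_k\to U$ in $W^{1,p}(Q_0)$, with $|U|\le2$. By \eqref{close}, $\sigma^k\to\sigma$ in $L^{p'}(Q_0)$, and by Lemma \ref{step}(i), $\dv\sigma^k\to\dv\sigma$ in $L^1(Q_0)$.

Outside $E$ the triples are eventually constant, so the limit $(U,\sigma,g)$ satisfies \eqref{M}. On $E_k\setminus E_{k+1}$ it coincides with $(U_{k+1},\sigma^{k+1},g_{k+1})$. There $G_k\le g\le G_{k+1}$ and, as $\sigma^k$ is constant on $E_k$, $|\dv\sigma|\le G_k^{1-3\theta}$. Since $p<p_*$, the first two conditions in \eqref{H} follow. The third holds because
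\[
\int_{Q_0}g\,dx\le\sum_kG_{k+1}|E_k|\le\sum_kG_k^{-1/2}.
\]
Lemma \ref{lift} provides $q$, $F$ and a bounded minimizer $u$ in $\Omega=Q_0\times(-1,1)$ with $|u-U|\le\frac1{10}$.

\medskip\noindent{\bf Step 2. The singular points.}
Fix $x\in E$ and $t\in(-1,1)$, and let $Q$ be the active box of level $G_k$ containing $x$. Passing to the next level changes $U_k$ inside $Q$, so we must identify regions where the limit $U$ is known.

First let $m=4$. The function $U$ equals the function $\tilde U$ of Step 1 in Lemma \ref{step} in the part of $Q$ outside the cells. It therefore exceeds $\frac13$ on $\{X_1>\frac12,\ |X'|_\infty<\frac12\}$, and it is less than $-\frac13$ on the opposite set. Thus the essential oscillation of $u$ is at least $\frac25$ in every neighborhood of $(x,t)$. This proves (ii).

Now let $m\ge5$ and $k\ge1$, and let $\rho$ be the smallest half side of $Q$. By \eqref{thin}, for large $k$ its direction $\e$ has label $2$ or $3$. These are the directions corresponding to the variables $y$ and $z$ of the saddle which produced $Q$. By Lemma \ref{step}(ii), the cube $\mathcal Q$ with center $x$ and half side $\rho/2$ is contained in $Q$.

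On $\mathcal Q+10\rho\,\e$, one of the variables $y,z$ lies in $[4,6]$ and the other in $[-\frac12,\frac12]$. The remaining coordinates stay within their ranges in $Q$. This cube lies in the same cell as $Q$ and misses $E_k$, so $U=U_k$ on it. By Lemma \ref{saddle}(i) we have $|W|=1$ there. Hence
\begin{equation}\label{big}
|U|\ge\tfrac12-o(1)\qquad\text{on }\mathcal Q+10\rho\,\e,\quad\text{as }k\to\infty.
\end{equation}
The sign of $U$ on this cube is positive if $\e$ corresponds to $y$, and negative if it corresponds to $z$. Along a subsequence this sign is constant; call it $\epsilon$. An approximate limit $c$ of $u$ at $(x,t)$ would therefore satisfy $\epsilon c\ge\frac25$.

We next estimate $U$ on $\mathcal Q$ itself. By \eqref{sides} and the strict inequality $\gamma_1<\gamma_2$, we have $\rho/\rho_1^k\le R_k^{-c_0}$ with $c_0=c_0(m,s)>0$. The parameter $K$ used in $Q$ satisfies $K\le h_k^2=R_k^{2\eta^3}$, and $|X_1(x)|\le\lambda_k^{-3}/K$ because $x\in E_{k+1}$. So $|Y_1|=K|X_1|\to0$ on $\mathcal Q$. We distinguish two cases.

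If $\e$ has label $2$, then $x$ lies within $o(\rho)$ of the plane $\{X_2=0\}$. If $\e$ has label $3$, then $|X_3(x)|\le\frac18$. In either case, the function inserted in the cell of $Q$ containing $x$ may have a nonzero sign on most of $\mathcal Q$, so we use the freedom to pass to a subset of $E$. The next step selects this subset and completes the argument.

\medskip\noindent{\bf Step 3. Both signs occur.}
Each cell is symmetric under the exchange of $Y_{m-1}$ and $Y_m$, and the proof of Lemma \ref{step} is unaffected if this exchange is made in $\Psi$ and in $\tau$. It leaves the cells, the active boxes and their labels unchanged, and it only interchanges the directions corresponding to $y$ and $z$. In particular the set $E$, the half sides $\rho_i^k$ and the direction $\e$ of the smallest side at each level are the same for all choices of these exchanges.

We now fix these choices once and for all. At even levels $k$ we let $\e$ correspond to $y$, and at odd levels to $z$. By \eqref{big}, for large $k$ we then have
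\[
(-1)^ku\ge\tfrac13\qquad\text{on }(\mathcal Q+10\rho\,\e)\times(t-\rho,t+\rho).
\]
This set fills a fixed fraction of a ball centered at $(x,t)$ with radius $C\rho\to0$. Hence $u$ has no approximate limit at $(x,t)$. No point of $E$ has to be discarded, and we obtain
\[
E\times(-1,1)\subset S_u.
\]

\medskip\noindent{\bf Step 4. The dimension.}
Let $\mu$ be the probability measure on $E$ which gives mass $1/N_k$ to each active box of level $G_k$. If $G_{k+1}^{-1/p_*}<r\le G_k^{-1/p_*}$, then by \eqref{sides} a ball of radius $r$ meets at most $G_k^{C\eta}$ of these disjoint boxes. By \eqref{count} and the identity $s(m-3)=m/p_*-2$,
\[
\mu(B_r)\le C_0\,G_k^{2-m/p_*+C\eta}\le C_0\,r^{m-2p_*-C\eta},
\]
with $C_0$ independent of $r$. The mass distribution principle, applied to $\mu\otimes dt$, gives
\[
\dim_{\mathcal H}S_u\ge n-2p_*-C\eta>d
\]
for $\eta$ small. This proves (i).
\end{proof}

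\begin{proof}[Proof of Theorem \ref{upper}]
We may assume $q\ge2$ and, subtracting an affine function, $F(0)=0$ and $DF(0)=0$. Fix a ball $B_r\Subset\Omega$, and let $u_j$ be mollifications of $u$ converging to it, so that $|u_j|\le M$ in $B_r$. Choose $\varepsilon_j\in(0,1)$ with $\varepsilon_j\int_{B_r}\br{Du_j}^q\to0$. Let $v_j$ minimize the integral of
\[
F_j(\xi)=F(\xi)+\varepsilon_j(\br\xi^q-1)
\]
in $u_j+W^{1,q}_0(B_r)$. By the maximum principle $|v_j|\le M$. Since $F_j$ has standard $q$-growth, $v_j\in C^1(B_r)\cap W^{2,2}_\loc(B_r)$ \cite[Chapter 8]{Giusti}. The integrands $F_j$ satisfy (F2) and (F3) uniformly, so by Lemma \ref{apriori} the sequence $Dv_j$ is bounded in $L^{2p}(B_{r/2})$.

By minimality and Jensen's inequality,
\[
\limsup_j\int_{B_r}F(Dv_j)\le\limsup_j\int_{B_r}F_j(Du_j)\le\int_{B_r}F(Du).
\]
A subsequence of $v_j$ therefore converges weakly in $W^{1,p}(B_r)$ to a minimizer with the boundary values of $u$. By strict convexity this minimizer is $u$, and so $Du\in L^{2p}(B_{r/2})$. The bound on $\dim_{\mathcal H}S_u$ follows from Lemma \ref{FZ}.
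\end{proof}

\end{document}
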